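\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\jp}{\langle p\rangle}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The sharp $N^{7/5}$ law for large polaron systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosonic polarons whose Coulomb repulsion exactly balances the attraction caused by the phonons. In the Pekar--Tomasevich approximation we prove that the ground state energy is $-AN^{7/5}+O(N)$, where $A$ is Dyson's constant. This confirms a conjecture of Benguria, Frank and Lieb, whose bounds differed by a factor $2^{2/5}$. We also obtain the exact leading term for the Fr\"ohlich Hamiltonian itself, for every value of the coupling constant.
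\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the energy of a large number of polarons with Bose statistics. We first describe them by the Pekar--Tomasevich functional
\begin{equation}\label{pt}
\cE_U[\psi]=\int_{\R^{3N}}\Big(\sum_{j=1}^N|\nabla_j\psi|^2+U\sum_{i<j}\frac{|\psi|^2}{|x_i-x_j|}\Big)dx-D(\rho_\psi,\rho_\psi).
\end{equation}
Here $\psi\in H^1(\R^{3N})$ is normalized in $L^2$, $\rho_\psi$ is its one-particle density, which has integral $N$, and
$$
D(\rho,\sigma)=\frac12\iint_{\R^3\times\R^3}\frac{\rho(x)\sigma(y)}{|x-y|}\,dx\,dy .
$$
Let $E_U(N)$ be the infimum of \eqref{pt} over symmetric $\psi$. Since $-D(\rho,\rho)=\inf_\sigma(D(\sigma,\sigma)-2D(\sigma,\rho))$, this is the ground state energy of $N$ particles in a background charge $\sigma$, minimized over $\sigma$. In particular, the infimum does not change if the symmetry requirement is removed.

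We recall the earlier results. For $U<1$ the energy is of order $-N^3$, and its asymptotics were found by Benguria and Bley \cite{BB}. For $U>1$ it is of order $-N$, by a theorem of Frank, Lieb, Seiringer and Thomas \cite{FLST}. For fermions see \cite{GM,BFL}. The neutral case $U=1$ is related to the charged Bose gas. For that system the formulas of Foldy \cite{Fo} and Dyson \cite{Dy} were proved by Lieb and Solovej \cite{LS1,LS2} and Solovej \cite{So}, after Conlon, Lieb and Yau \cite{CLY} had established the exponents. Building on \cite{LS2,So}, Benguria, Frank and Lieb \cite{BFL} showed that
\begin{equation}\label{bfl}
-2^{2/5}AN^{7/5}(1+o(1))\le E_1(N)\le -AN^{7/5}+CN^{7/5-1/35},
\end{equation}
where
\begin{equation}\label{A}
-A=\inf_{\|\Phi\|_2=1}\Big\{\int_{\R^3}|\nabla\Phi|^2-I_0\int_{\R^3}|\Phi|^{5/2}\Big\},
\qquad I_0=\frac25\Big(\frac2\pi\Big)^{1/4}\frac{\Gamma(3/4)}{\Gamma(5/4)} .
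\end{equation}
They conjectured that the constant in the upper bound is sharp. We are not aware of any later improvement of \eqref{bfl}. Our main result proves the conjecture, with a remainder that is bounded per particle.

\begin{theorem}\label{main}
There is a constant $C$ such that for all $N\ge1$,
\begin{equation}\label{eq:main}
-AN^{7/5}-CN\le E_1(N)\le -AN^{7/5}+CN .
\end{equation}
\end{theorem}

\begin{remark}
In the formal high density expansion for the homogeneous charged Bose gas, Foldy's term is followed by a non-zero multiple of the particle number \cite{LF,WM}. We therefore expect that the order of the remainder in \eqref{eq:main} is optimal. We do not prove this, and we do not identify the coefficient of $N$.
\end{remark}

Our second theorem removes the Pekar--Tomasevich approximation. In the normalization of \cite{BFL}, the neutral Fr\"ohlich Hamiltonian is
$$
H^{(N)}_\alpha=\sum_{j=1}^N\Big(-\Delta_j+\frac{\sqrt\alpha}{2\pi}\int_{\R^3}\big(a_ke^{ik\cdot x_j}+a_k^*e^{-ik\cdot x_j}\big)\frac{dk}{|k|}\Big)+\sum_{i<j}\frac{\alpha}{|x_i-x_j|}+\int_{\R^3}a_k^*a_k\,dk .
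$$
It acts in the tensor product of $L^2_{\rm symm}(\R^{3N})$ with the phonon Fock space. Product states give $\inf\spec H_\alpha^{(N)}\le\alpha^2E_1(N)$, see \cite{FLST,BFL}. We show in the appendix that this bound is asymptotically exact as $N\to\infty$, even at weak coupling.

\begin{theorem}\label{main2}
For every $\alpha>0$ there is a constant $C_\alpha$ such that for all $N\ge2$,
$$
-A\alpha^2N^{7/5}-C_\alpha N^{6/5}\sqrt{\log N}\le\inf\spec H^{(N)}_\alpha\le-A\alpha^2N^{7/5}+C\alpha^2N .
$$
\end{theorem}

We do not expect the remainder in this lower bound to be optimal.

\section{Proof of Theorem \ref{main}}

We write $v(x)=|x|^{-1}$, $D(f)=D(f,f)$, and $T[\psi]$ for the kinetic energy. If a state has density $\rho$, with $\int\rho=n$, and pair density $\rho^{(2)}$, we put $h=\rho^{(2)}-\rho\otimes\rho$. Then $\cE_1=T+\cI$, where
\begin{equation}\label{ind}
\cI=\frac12\iint h(x,y)v(x-y)\,dx\,dy=\lim_{K\to\infty}\frac1{4\pi^2}\int_{|p|<K}\frac{\cS(p)-n}{p^2}\,dp
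\end{equation}
and $\cS(p)$ is the variance of $\sum_je^{ip\cdot x_j}$. The second equality holds by dominated convergence, since the Coulomb kernels with Fourier cutoff are bounded by $Cv$. The constant $I_0$ enters through Foldy's integral (see \cite{BFL}) and its derivative,
\begin{gather}
\frac12\int_{\R^3}\Big(\sqrt{p^4+8\pi\rho}-p^2-\frac{4\pi\rho}{p^2}\Big)\frac{dp}{(2\pi)^3}=-I_0\rho^{5/4},\label{foldy}\\
\frac1{4\pi^2}\int_{\R^3}\Big(\frac1{\sqrt{p^4+8\pi\rho}}-\frac1{p^2}\Big)dp=-\frac54I_0\rho^{1/4}.\label{foldy2}
\end{gather}
By scaling, the infimum in \eqref{A} under the constraint $\|\Phi\|_2^2=n$ is $-An^{7/5}$.

\subsection{The lower bound}

\subsubsection{Introduction}
The factor $2^{2/5}$ in \eqref{bfl} comes from a comparison with the two-component gas. We make no such comparison, and we use neither Bogolubov's approximation nor a localization to boxes. Instead we switch on the interaction gradually and bound $\cS(p)$ from below in each intermediate ground state. The bound comes from the first and third frequency moments of the density response, which involve only one- and two-particle quantities. Such sum rule bounds on the structure factor of a homogeneous Bose liquid go back to Mihara and Puff \cite{MP}, and Mermin \cite{Me} used a related idea for the classical plasma. Our task is to make the method work for a system that determines its own non-constant density.

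\subsubsection{First step}
For $0\le\lambda\le1$ and $0<\epsilon\le1$ let
$$
\cF_\lambda[\psi]=T[\psi]+\lambda\,\cI[\psi]-\theta\int\rho_\psi^{5/4}+\epsilon\int|x|^2\rho_\psi,\qquad\theta=I_0(1-\lambda^{5/4}).
$$
Let $e_\lambda(n)$ be its infimum over normalized symmetric $n$-particle functions, with $e_\lambda(0)=0$. By Sobolev's inequality, $D(\rho_\psi)\le Cn^{3/2}T^{1/2}$ and $\int\rho_\psi^{5/4}\le Cn^{7/8}T^{3/8}$. So $e_\lambda(n)$ has a lower bound depending only on $n$. The confining term makes minimizing sequences compact in $L^2$. Hence minimizers exist, also when $\lambda\in[0,1]$ is varied, and they can be chosen non-negative. All constants below are independent of $n,\lambda,\epsilon$.

\begin{proposition}\label{lower}
There are $n_0$ and $C_0$ with the following property. If $\lambda>0$, $n\ge n_0$ and
\begin{equation}\label{bind}
\mu:=e_\lambda(n-1)-e_\lambda(n)\ge An^{2/5},
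\end{equation}
then every non-negative minimizer $\psi$ for $e_\lambda(n)$ satisfies
$$
\cI[\psi]\ge-\frac54I_0\lambda^{1/4}\int\rho_\psi^{5/4}-C_0\lambda^{-1/4}n .
$$
\end{proposition}

\subsubsection{From Proposition \ref{lower} to the lower bound}
Choose $K>\frac43C_0$ so large that $e_\lambda(n)+Kn\ge0$ for all $n<n_0$. We minimize
$$
\cF_\lambda[\psi]+An^{7/5}+K(1+\lambda^{3/4})n
$$
jointly over $\lambda\in[0,1]$, $0\le n\le N$ and $\psi$. Suppose that the minimum is negative. Then $n\ge n_0$ at a minimizer. Moreover $\lambda>0$, because the inequality $T[\psi]\ge\int|\nabla\sqrt{\rho_\psi}|^2$ of \cite{HO} gives $e_0(n)\ge-An^{7/5}$. Comparing $n$ with $n-1$ we find $\mu\ge A(n^{7/5}-(n-1)^{7/5})\ge An^{2/5}$. By the proposition, the derivative with respect to $\lambda$ at fixed $\psi$ is
$$
\cI[\psi]+\tfrac54I_0\lambda^{1/4}\int\rho_\psi^{5/4}+\tfrac34K\lambda^{-1/4}n>0 .
$$
So decreasing $\lambda$ lowers the value, a contradiction. Thus $e_1(N)\ge-AN^{7/5}-2KN$. Letting $\epsilon\to0$ proves the lower bound in \eqref{eq:main}.

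\subsubsection{Proof of Proposition \ref{lower}, Step 1}
We fix $\lambda,n,\psi$ as in the proposition and write $\cF=\cF_\lambda$, $e=e_\lambda$, $\rho=\rho_\psi$, $\phi=\sqrt\rho$. As in \cite{FLST,BFL} we linearize. With $V=\epsilon|x|^2-\frac54\theta\rho^{1/4}$, let
$$
H_m=\sum_{j=1}^m\big(-\Delta_j+(V-\lambda v*\rho)(x_j)\big)+\lambda\sum_{i<j}v(x_i-x_j)+\lambda D(\rho)+\frac\theta4\int\rho^{5/4}.
$$
For a normalized symmetric $m$-particle function $\chi$,
\begin{equation}\label{lin}
(\chi,H_m\chi)=\cF[\chi]+\lambda D(\rho_\chi-\rho)+\theta B(\rho_\chi),
\end{equation}
where $B(\sigma)=\int(\sigma^{5/4}-\frac54\rho^{1/4}\sigma+\frac14\rho^{5/4})\ge0$. Hence
$$
\Omega=H_n-e(n)\ge0,\qquad\Omega\psi=0,\qquad\Omega'=H_{n-1}-e(n-1)\ge0 .
$$
In particular $\psi>0$ a.e.\ and $\psi\in H^2$, so $\rho$ is bounded and continuous.

For a function $f$ on $\R^3$ let $\nu(f)=\sum_{j=1}^{n-1}f(x_j)-\int f\rho$. Since $|\int fg|^2\le\|\nabla f\|^2D(g)$ for $f\in\dot H^1(\R^3)$, \eqref{lin} gives for normalized $\chi$
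\begin{equation}\label{dom}
\lambda\,(\chi,\nu(f)\chi)^2\le\|\nabla f\|^2(\chi,\Omega'\chi).
\end{equation}
If $f$ is also Lipschitz, then for every $a>0$
\begin{equation}\label{dom2}
\lambda\|\nu(f)\chi\|^2\le\|\nabla f\|^2\Big((\chi,\Omega'\chi)+\frac C{a^2}\int\rho_\chi|\nabla f|^2\Big)+\lambda a^2 .
\end{equation}
To see this, take $j\in C_c^\infty(-1,1)$ with $\int j^2=1$ and put $\chi_y=a^{-1/2}j((\nu(f)-y)/a)\chi$. In the state $\chi_y$ the variance of $\nu(f)$ is at most $a^2$. So \eqref{dom} gives $\lambda\|\nu(f)\chi_y\|^2\le\|\nabla f\|^2(\chi_y,\Omega'\chi_y)+\lambda a^2\|\chi_y\|^2$. Now integrate over $y\in\R$ and use the IMS formula.

Following \cite{HO}, we view $u(x)=\sqrt n\,\psi(x,\cdot)$ as a function with values in the $(n-1)$-particle space. Then $\rho=\|u\|^2$. We define functions $\tau,q,\fe\ge0$ on $\R^3$ by
$$
\tau=\|\nabla u\|^2\ge|\nabla\phi|^2,\qquad\rho q=(u,\Omega'u),\qquad\fe=\tau+\rho q+n^{2/5}\rho .
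$$
Note that $(u(x),\nu(f)u(x))=\int h(x,y)f(y)\,dy$. The equation $\Omega\psi=0$ reads
$$
\big(-\Delta_x+V(x)+\lambda\nu(v(x-\cdot))+\Omega'+\mu\big)u(x)=0 .
$$
Call $w>0$ \emph{admissible} if it is bounded and $\int\rho|\nabla w|^2/w<\infty$. Testing the equation with $wu$ gives
\begin{equation}\label{local}
\frac12\int\nabla w\cdot\nabla\rho+\int w\big(\tau+\rho q+(\mu+V)\rho\big)+\lambda\iint w(x)h(x,y)v(x-y)=0 .
\end{equation}

\begin{lemma}\label{cacc}
There is $r_0>0$ such that for each $0<r\le r_0$ there is a measure $G_r\ge0$ of mass at most $Cr^3$ with
$$
\frac12\int\nabla w\cdot\nabla\rho+\int w\Big(\frac34\tau+\frac12\rho q+\mu\rho\Big)\le C\int w\rho\Big(\frac1r+G_r*\rho\Big)+Cr\int\rho\frac{|\nabla w|^2}w
$$
for all admissible $w$.
\end{lemma}

\begin{proof}
We bound the last term in \eqref{local} from below. Let $s=r^{3/2}$ and $v_r=\min\{v,1/r\}$, and write $v=v_r+(v_s-v_r)+(v-v_s)$.

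Since $\|\nabla v_r\|^2=4\pi/r$, \eqref{dom} shows that the first part contributes at least $-\int w\rho\,(q/8+C/r)$. The third part is non-negative, so it contributes at least $-\int w\rho\,((v-v_s)*\rho)$. Its integral is $Cs^2=Cr^3$.

The second part is the divergence of the Lipschitz field $f(x)=\frac{x}{4\pi|x|^3}\int_{|y|<|x|}(v_s-v_r)\,dy$. It satisfies
$$
|\nabla f|^2\le g:=\frac{C}{(s^2+x^2)(1+x^2/r^2)^2},\qquad\int g\le Cr,\qquad\|\nabla g\|^2\le Cs^{-3}.
$$
With $F(x)=\nu(f(x-\cdot))$, the contribution of this part is
$$
\lambda\int w\,(u,(\dv F)u)=-\lambda\int\nabla w\cdot(u,Fu)-2\lambda\int w\,(\nabla u,Fu).
$$
By \eqref{dom}, $\lambda|(u,Fu)|\le C\rho\sqrt{rq}$. So the first term is at least $-\frac18\int w\rho q-Cr\int\rho|\nabla w|^2/w$. The second is at least $-\int w(\tau/4+4\lambda\|Fu\|^2)$. We apply \eqref{dom2} to the components of $f(x-\cdot)$, with $\chi=u(x)/\phi(x)$ and $a^2=1/(\lambda r)$. By \eqref{dom}, $\lambda\int\rho_\chi\,g(x-\cdot)\le g*\rho+Cs^{-3/2}\sqrt q$. Therefore
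$$
\lambda\|Fu\|^2\le C\rho\big(rq+r^2g*\rho+r^{-1/4}\sqrt q+r^{-1}\big)\le C\rho\big(r^{1/2}q+r^{-1}+r^2g*\rho\big).
$$
For small $r$ the term $4Cr^{1/2}\rho q$ is at most $\rho q/4$. Finally, $V\ge-C(r^{-1}+r^3\rho)$. The lemma follows with $G_r=(v-v_s)+r^2g+r^3\delta_0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{lower}, Step 2}
For $k>0$ let $\eta_k(x)=\frac{k^3}{8\pi}e^{-k|x|}$, which has integral one, and let $\rho_k=\eta_k*\rho$.

\begin{lemma}\label{apriori}
If $n_0$ is large enough, then
$$
\rho\le Cn^{8/5},\qquad\rho\le C\rho_k\ \text{ for all }k\ge n^{1/5},\qquad\int\fe\,\rho^{-1/4}\le Cn .
$$
\end{lemma}

\begin{proof}
Let $\Lambda=\max\{\|\rho\|_\infty^{1/8},n^{1/5}\}$ and $k\ge\Lambda$. The function $w_k=\frac{k^3}{32\pi}(1+k|x|)e^{-k|x|}$ satisfies
$$
\partial_k\eta_k=-4k^{-3}\Delta w_k,\qquad|\nabla w_k|\le kw_k,\qquad w_k\le C\eta_{k/2}.
$$
Lemma \ref{cacc} with $w=w_k(x-\cdot)$ and $r=1/\max\{\Lambda^2,k\}$ gives
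$$
\partial_k\rho_k(x)\le Ck^{-3}(\Lambda^2+k)\rho_{k/2}(x).
$$
The coefficient has a bounded integral over $[\Lambda,\infty)$. Fix $k_1\ge\Lambda$ and apply Gronwall's inequality to $\sup_{k_1\le k'\le k}\rho_{k'}(x)$ for $k\ge2k_1$. At $k=2k_1$ this quantity is at most $8\rho_{k_1}(x)$. Letting $k\to\infty$ we obtain $\rho\le C\rho_{k_1}$. For $k_1=\Lambda$ this gives $\|\rho\|_\infty\le C\Lambda^3n$, hence $\Lambda\le Cn^{1/5}$. The first two claims follow, since $\rho_\Lambda\le(\Lambda/k)^3\rho_k$ for $k\le\Lambda$.

For the third claim take $w=(\rho+\delta)^{-1/4}$ with $\delta>0$. Then $\nabla w\cdot\nabla\rho\ge-w\tau$ and $\rho|\nabla w|^2/w\le w\tau/4$. Take $r=Rn^{-2/5}$, with the constant $R$ so large that, by \eqref{bind}, the term $C/r$ in Lemma \ref{cacc} is at most $\mu/2$. For large $n_0$ the last term in that lemma is absorbed as well. By H\"older's and Young's inequalities,
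$$
\int w\,\fe\le C\int\rho^{3/4}\,(G_r*\rho)\le Cr^3\int\rho^{7/4}\le Cn .
$$
Now let $\delta\to0$.
\end{proof}

\subsubsection{Proof of Proposition \ref{lower}, Step 3}
We come to the sum rule. For a real function $f\in C_b^1(\R^3)$ let $a_f=(\sum_jf(x_j)-\int f\rho)\psi$. By the spectral theorem,
\begin{equation}\label{spectral}
\|a_f\|^2\ge\frac2\pi\int_0^\infty\Big(a_f,\frac\Omega{\Omega^2+t^2}\,a_f\Big)dt .
\end{equation}

\begin{lemma}\label{sumrule}
For every real vector field $X\in C_b^2(\R^3)$ and every $t>0$,
$$
\Big(a_f,\frac\Omega{\Omega^2+t^2}\,a_f\Big)\ge2\int\rho X\cdot\nabla f-t^2\int\rho|X|^2-M(X).
$$
Here, with $\delta X=X(x)-X(y)$ and a universal real bilinear map $Q$,
\begin{align*}
M(X)={}&\int\rho|\nabla\dv X|^2+8\pi\lambda\int\rho^2|X|^2+\lambda\iint h(x,y)\,\delta X\cdot\nabla^2v(x-y)\,\delta X\\
&+\int\nabla\rho\cdot Q(\nabla X,\nabla^2X)+C\int\fe\,\big(|\nabla X|^2+n^{2/5}|X|^2\big).
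\end{align*}
\end{lemma}

\begin{proof}
Let $b=-\sum_j(2X(x_j)\cdot\nabla_j+\dv X(x_j))\psi$. Integration by parts gives $(a_f,b)=\int\rho X\cdot\nabla f$. By the Schwarz inequality it suffices to prove
$$
(b,\Omega^{-1}b)\le\int\rho|X|^2\qquad\text{and}\qquad(b,\Omega b)\le M(X).
$$
By the diamagnetic inequality, $\Omega$ remains non-negative if $\nabla_j$ is replaced by $\nabla_j+isX(x_j)$. Evaluate this form at $\psi+is\chi$ with $\chi$ real. The terms of order $s^2$ give $(\chi,\Omega\chi)+2(\chi,b)+\int\rho|X|^2\ge0$ for all $\chi$, which is the first bound.

For the second bound we transport $\psi$ by the map $\Theta_s(x)=x+sX(x)$, with Jacobian $J_s$. That is, we define $\psi_s(\Theta_sx_1,\dots,\Theta_sx_n)=\psi(x_1,\dots,x_n)\prod_jJ_s(x_j)^{-1/2}$, and we call its density $\sigma_s$. Then $(\psi_s-\psi)/s\to b/2$ in $L^2$. Since $\Omega\psi=0$, lower semicontinuity and \eqref{lin} give
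$$
(b,\Omega b)\le4\liminf_{s\to0}s^{-2}\big(\cF[\psi_s]-\cF[\psi]+\lambda D(\sigma_s-\rho)+\theta B(\sigma_s)\big).
$$
After a change of variables, $\cF[\psi_s]$ is smooth in $s$. Its linear term vanishes by minimality. The kinetic energy is
$$
T[\psi_s]=\sum_j\int\Big|(\Theta_s'(x_j)^{\rm T})^{-1}\Big(\nabla_j\psi-\frac12\psi\,\nabla\log J_s(x_j)\Big)\Big|^2,
$$
and $\log J_s=s\dv X-\frac{s^2}2\operatorname{tr}(\nabla X)^2+O(s^3)$. Its $s^2$ coefficient is therefore
$$
\frac14\int\rho|\nabla\dv X|^2+\frac14\int\nabla\rho\cdot Q(\nabla X,\nabla^2X)+O\Big(\int\tau|\nabla X|^2\Big),
$$
where $Q$ collects the terms containing $\psi\nabla_j\psi$. The $s^2$ coefficient of $\cI[\psi_s]=\frac12\iint h\,v(x-y+s\,\delta X)$ is $\frac14\iint h\,\delta X\cdot\nabla^2v\,\delta X$. This integral converges absolutely because $X$ is Lipschitz. The $s^2$ coefficients of $\int\sigma_s^{5/4}=\int\rho^{5/4}J_s^{-1/4}$ and of the confining term are $O(\int\rho^{5/4}|\nabla X|^2)$ and $\epsilon\int\rho|X|^2$.

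Next, $\sigma_s-\rho=-\dv\int_0^s\sigma_{s'}\,(X\circ\Theta_{s'}^{-1})\,ds'$ and $D(\dv Y)\le2\pi\|Y\|^2$. Hence $D(\sigma_s-\rho)\le2\pi s^2\int\rho^2|X|^2+o(s^2)$. Finally, by homogeneity, the integrand of $B(\sigma)$ is at most $C(\sigma^{5/8}-\rho^{5/8})^2$. Since $\rho^{5/8}\in H^1$, this gives
$$
B(\sigma_s)\le Cs^2\int\big(\rho^{1/4}\tau|X|^2+\rho^{5/4}|\nabla X|^2\big)+o(s^2).
$$
Adding these terms and using $\rho^{1/4}\le Cn^{2/5}$ proves the lemma.
\end{proof}

\subsubsection{Proof of Proposition \ref{lower}, Step 4}
For $p\in\R^3$ and $k=|p|$ put
$$
\omega=\sqrt{k^4+8\pi\lambda\rho},\qquad\omega_k=\sqrt{k^4+8\pi\lambda\rho_k},\qquad c=\frac1{t^2+\omega_k^2},\qquad\tau_k=\eta_k*\tau .
$$
Assume first that $k\ge n^{1/5}$. From $|\nabla\eta_k|\le k\eta_k$ and $|\nabla\rho|\le2\phi\sqrt\tau$ we get $|\nabla\rho_k|\le k\rho_k$ and $|\nabla\rho_k|+k^{-1}|\nabla^2\rho_k|\le C\sqrt{\rho_k\tau_k}$. Together with $\rho\le C\rho_k$ this gives
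\begin{gather}
|\nabla c|\le kc,\qquad\phi|\nabla c|+k^{-1}\phi|\nabla^2c|\le Cc\sqrt{\tau_k},\qquad\phi|\nabla\omega_k|\le C\omega_k\sqrt{\tau_k},\label{cbounds}\\
\omega\le C\omega_k,\qquad\omega_k(x)^{-1}\le e^{k|x-y|/2}\,\omega_k(y)^{-1}.\label{slow}
\end{gather}

We apply Lemma \ref{sumrule} to $f=\cos p\cdot x$ and to $f=\sin p\cdot x$, each time with $X=c\nabla f$, and add the results. The two fields are the real and imaginary parts of $Z=ip\,c\,e^{ip\cdot x}$. We have $|\nabla Z|^2+n^{2/5}|Z|^2\le Ck^4c^2$ and
\begin{gather*}
|\nabla\dv Z|^2=k^6c^2-2k^2c\,(p\cdot\nabla)^2c+O\big(k^4|\nabla c|^2+k^2|\nabla^2c|^2\big),\\
|\operatorname{Re}Q(\nabla Z,\nabla^2\overline Z)|\le Ck^2\big(k^2c+|\nabla^2c|\big)|\nabla c| .
\end{gather*}
The second bound holds because the terms proportional to $c^2$ and to $c\nabla^2c$ are purely imaginary. We integrate the term $\rho c(p\cdot\nabla)^2c$ by parts once and use \eqref{cbounds}. The sum of the two values of $M$ is then at most
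$$
k^2\int\rho c^2\omega^2+Ck^4\int c^2(\fe+\tau_k)+\lambda\iint h(x,y)\big|c(x)e^{ip\cdot x}-c(y)e^{ip\cdot y}\big|^2(p\cdot\nabla)^2v(x-y).
$$
Let $z=x-y$. The squared modulus equals $(c(x)-c(y))^2+2c(x)c(y)(1-\cos p\cdot z)$. Now average over the direction of $p$. The first summand drops out because $v$ is harmonic away from $0$. The average of $(1-\cos p\cdot z)(p\cdot\nabla)^2v(z)$ is $k^4\,\Xi(k|z|)/|z|$, where
$$
\Xi(s)=\frac1{s^2}\int_0^1(3y^2-1)(1-\cos sy)\,dy,\qquad\Xi(0)=\frac2{15},\qquad|\Xi|+|\Xi'|\le\frac C{(1+s)^2}.
$$
The $t$ integrals in \eqref{spectral} are $\frac2\pi\int_0^\infty c\,dt=\omega_k^{-1}$ and
$$
\frac2\pi\int_0^\infty c(x)c(y)\,dt=m(x,y):=\frac1{\omega_k(x)\omega_k(y)(\omega_k(x)+\omega_k(y))}.
$$
Thus the average $\overline\cS(k)$ of $\cS$ over the sphere $|p|=k$ satisfies
\begin{equation}\label{Sbound}
\frac{\overline\cS(k)}{k^2}\ge\int\frac\rho\omega-\cR_{\rm sm}-\cR_{\rm kin}-\cR_{\rm xc},
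\end{equation}
where
\begin{gather*}
\cR_{\rm sm}=\int\rho\Big(\frac1\omega-\frac1{\omega_k}+\frac{\omega^2-\omega_k^2}{2\omega_k^3}\Big)=\int\rho\,\frac{(\omega-\omega_k)^2(\omega+2\omega_k)}{2\omega\omega_k^3},\\
\cR_{\rm kin}=Ck^2\int\frac{\fe+\tau_k}{\omega_k^3},\qquad\cR_{\rm xc}=2\lambda k^2\iint h(x,y)\frac{\Xi(k|z|)\,m(x,y)}{|z|}.
\end{gather*}
We compare these errors with $\cR=k^{-2}\int\fe/\omega_k$.

\medskip
\emph{Bound on $\cR_{\rm kin}$.} By \eqref{slow}, $\eta_k*\omega_k^{-1}\le C\omega_k^{-1}$. Since $\omega_k\ge k^2$, we get $\cR_{\rm kin}\le C\cR$.

\medskip
\emph{Bound on $\cR_{\rm sm}$.} We have $(\omega-\omega_k)^2\le8\pi\lambda(\phi-\sqrt{\rho_k})^2$ and $8\pi\lambda\rho\le\omega^2\le C\omega_k^2$. So $\cR_{\rm sm}\le C\int(\phi-\sqrt{\rho_k})^2/\omega_k$. By the triangle inequality in $L^2(\eta_k)$,
$$
\big(\phi(x)-\sqrt{\rho_k(x)}\big)^2\le\int\eta_k(y)|\phi(x+y)-\phi(x)|^2dy\le\int\eta_k(y)|y|^2\int_0^1\tau(x+sy)\,ds\,dy .
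$$
With \eqref{slow} this gives $\cR_{\rm sm}\le C\cR$.

\medskip
\emph{Bound on $\cR_{\rm xc}$.} Write
$$
\frac{\Xi(k|z|)\,m(x,y)}{|z|}=\frac{\Xi(0)}{2\omega_k(x)^3}\,v(z)+W_x(y).
$$
Since $\Xi(0)>0$, the first part requires an upper bound on the last term of \eqref{local}, with $w=\omega_k^{-3}$. Dropping the non-negative terms there and using \eqref{cbounds}, we find that this part contributes at most
$$
Ck^2\int\omega_k^{-3}\big(\sqrt{\tau\tau_k}+\rho^{5/4}\big)\le C\cR .
$$
For the second part let $\overline m=k^{-2}\omega_k(x)^{-2}$. Then $m\le\overline m$ and $|\nabla_ym|\le k\overline m$. Hence $|\nabla W_x|\le C\overline m\min\{k/|z|,|z|^{-2}\}$, and so $\|\nabla W_x\|\le Ck^{1/2}\,\overline m$. By \eqref{dom},
$$
\cR_{\rm xc}\le C\cR+Ck^{1/2}\int\rho\sqrt q\,\omega_k^{-2}.
$$

\medskip
Since $\omega\le C\omega_k$, we have shown that
$$
\frac{\overline\cS(k)}{k^2}\ge\int\frac\rho\omega-C\int\Big(\frac{\fe}{k^2\omega}+\frac{k^{1/2}\rho\sqrt q}{\omega^2}\Big).
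$$
For $k<n^{1/5}$ the same inequality holds trivially, because then $\rho\le\fe/k^2$. We integrate over $p$ and use \eqref{ind} and \eqref{foldy2}:
$$
\cI[\psi]\ge-\frac54I_0\lambda^{1/4}\int\rho^{5/4}-C\int\Big(\fe\,(\lambda\rho)^{-1/4}+\rho\sqrt q\,(\lambda\rho)^{-1/8}\Big).
$$
The last summand is at most $\rho+\rho q(\lambda\rho)^{-1/4}$. By Lemma \ref{apriori} the error is at most $C\lambda^{-1/4}n$. This proves Proposition \ref{lower}. \qed

\subsection{The upper bound}

\subsubsection{Introduction}
The upper bounds in \cite{So,BFL} use Bogolubov states. We use a Jastrow state, whose square is a classical Gibbs measure. Its energy can be written in terms of variances, and these obey an inequality of Brascamp--Lieb type with no error term. As in \cite{So,BFL}, we first allow the particle number to fluctuate.

\begin{proposition}\label{upper}
For every large real $n$ there are probabilities $(P_m)_{m\ge0}$, with mean $n$ and variance at most $n$, and normalized symmetric $\psi_m\in H^1(\R^{3m})$ such that
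$$
\sum_mP_m\,\cE_1[\psi_m]\le-An^{7/5}+Cn .
$$
\end{proposition}

\subsubsection{From Proposition \ref{upper} to the upper bound}
By the lower bound, $\Delta_m=E_1(m)+Am^{7/5}+2Km\ge0$. Since $\sum P_mm^{7/5}\le(n^2+n)^{7/10}$, the proposition gives $\sum P_m\Delta_m\le Cn$. By Chebyshev's inequality there is an $m$ with $|m-n|\le2\sqrt n$ and $\Delta_m\le Cn$. For $n=N-2\sqrt N$ we have $N-4\sqrt N\le m\le N$. The function $E_1$ is non-increasing, because $\cE_1[\psi\otimes\chi]=\cE_1[\psi]+\cE_1[\chi]$ and $E_1(1)\le0$. Thus $E_1(N)\le E_1(m)\le-AN^{7/5}+CN$ for large $N$, and for all $N$ after enlarging $C$.

\subsubsection{Proof of Proposition \ref{upper}, Step 1}
Let $w(x,y)$ be a smooth, real, symmetric, positive semidefinite kernel with $w(x,x)\le1/2$. Let $z\ge0$ be bounded with compact support. We consider the probability measure on finite configurations $\xi=\{x_1,\dots,x_m\}$ proportional to
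\begin{equation}\label{gibbs}
\frac1{m!}\prod_iz(x_i)\prod_{i<j}\big(1-w(x_i,x_j)\big)\,dx_1\cdots dx_m .
\end{equation}
The kernel $u=-\log(1-w)=\sum_{l\ge1}w(x,y)^l/l$ is positive semidefinite by Schur's product theorem. So the second product is at most $2^{m/2}$, and $|\xi|$ has all exponential moments. With $r(x,\xi)=z(x)\prod_{y\in\xi}(1-w(x,y))$ we have, directly from \eqref{gibbs},
\begin{equation}\label{gnz}
\E\sum_{x\in\xi}G(x,\xi\setminus x)=\E\int r(x,\xi)G(x,\xi)\,dx .
\end{equation}
In particular $\rho(x)=\E r(x)$ and $\rho^{(2)}(x,y)=(1-w(x,y))\E[r(x)r(y)]$.

\begin{lemma}\label{cov}
For bounded real $f$ and compactly supported real $g\in L^1$,
\begin{gather}
\Var\Big(\sum_{x\in\xi}f(x)\Big)\le\int\rho\,|f-wg|^2+(g,wg),\label{BL}\\
\rho^{(2)}(x,y)\le\rho(x)\rho(y)\big(1+Cw(x,x)+Cw(y,y)\big).\label{pair}
\end{gather}
\end{lemma}

The proof rests on the Bochner identity for birth and death dynamics of \cite{KL,BCDP}. Kondratiev, Kuna and Ohlerich \cite{KKO} combined this identity with the positive definiteness of $w$ to obtain a spectral gap. Here we keep the term containing $w$.

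\begin{proof}
Let $d_xF=F(\xi\cup x)-F(\xi)$. Suppose that $d_xY=a(x,\xi)+(wg_\xi)(x)$, where $g_\xi$ is a signed measure on the support of $z$, and that $Y$, $a$ and the total variation of $g_\xi$ grow at most exponentially in $|\xi|$. We claim that
\begin{equation}\label{claim}
\Var Y\le\E\Big[\int ra^2+(g_\xi,wg_\xi)\Big].
\end{equation}
Condition the measure on $|\xi|\le M$. Then \eqref{gnz} holds with $r$ set to zero when $|\xi|=M$. Moreover $r(y,\xi\cup x)=(1-\tilde w(x,y))r(y,\xi)$, where $\tilde w=w$ if $|\xi|\le M-2$ and $\tilde w=1$ if $|\xi|=M-1$. The operator
$$
\mathcal LF=\sum_{x\in\xi}\big(F(\xi)-F(\xi\setminus x)\big)-\int r\,d_xF\,dx
$$
is bounded and satisfies $\E[Y\mathcal LF]=\E\int r\,d_xY\,d_xF$. So it is self-adjoint, its kernel consists of the constants, and its range is dense in the functions of mean zero. A direct calculation gives
\begin{align*}
d_x\mathcal LF={}&d_xF+\sum_{y\in\xi}(d_xd_yF)(\xi\setminus y)-\int r(y)(1-\tilde w(x,y))\,d_xd_yF\,dy\\
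&+\int r(y)\tilde w(x,y)\,d_yF\,dy .
\end{align*}
Multiply by $r(x)d_xF$, integrate, and apply \eqref{gnz} to the sum over $y$. The result is
$$
\E(\mathcal LF)^2=\E\int r(d_xF)^2+\E\iint r(x)r(y)\big[(1-\tilde w)(d_xd_yF)^2+\tilde w\,d_xF\,d_yF\big].
$$
Drop the non-negative term containing $(d_xd_yF)^2$. The Schwarz inequality then yields
$$
\big(\E[Y\mathcal LF]\big)^2\le\E(\mathcal LF)^2\;\E\Big[\int ra^2+(g_\xi,wg_\xi)+1_{\{|\xi|=M-1\}}\int r(d_xY)^2\Big].
$$
Taking the supremum over $F$ and letting $M\to\infty$ proves \eqref{claim}.

The choice $Y=\sum f(x)$, $a=f-wg$ gives \eqref{BL}. For $Y=r(x_0,\xi)$ we have $d_xY=-w(x,x_0)Y$, so we can take $a=0$ and $g_\xi=-Y\delta_{x_0}$. This gives $\E r(x_0)^2\le\rho(x_0)^2/(1-w(x_0,x_0))$. Now \eqref{pair} follows from the Schwarz inequality and $|w(x,y)|^2\le w(x,x)w(y,y)$.
\end{proof}

\subsubsection{Proof of Proposition \ref{upper}, Step 2}
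Let $0\le\phi\in C_c^\infty(\R^3)$ with $\int\phi^2=n$. We choose $z=\phi^2e^\gamma$ so that the density is exactly $\rho=\phi^2$. This is the classical inverse problem (cf.\ \cite{CCL}), and in our setting it has a short solution. For $0\le s\le1$ and $\gamma\in C(\operatorname{supp}\phi)$ put
$$
\mathcal T_s(\gamma)(x)=-\log\E\prod_{y\in\xi}(1-sw(x,y)),
$$
where $\E$ refers to \eqref{gibbs} with $\phi^2e^\gamma$ and $sw$. This map is continuous and compact, since $w$ is smooth, and $\mathcal T_0=0$. At a fixed point the density is $\phi^2$, so $\E|\xi|=n$. Jensen's inequality then gives $\gamma\le n\log2$. Hence $\int z\le2^nn$ and $\gamma\ge-\log\E(3/2)^{|\xi|}\ge-3\cdot2^nn$. By the Leray--Schauder theorem \cite[Thm.~11.6]{GT}, $\mathcal T_1$ has a fixed point $\gamma$. It is smooth, by the formula for $\mathcal T_1$.

Let $P_m$ be the probability that $|\xi|=m$, and let $\psi_m$ be the normalized square root of the density in \eqref{gibbs}. By \eqref{BL} with $f=1$ and $g=0$, the variance of $|\xi|$ is at most $n$.

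Let $\E_x$ and $\Var_x$ refer to the measure $r(x,\xi)\,d\mathbb P(\xi)/\rho(x)$. It is again of the form \eqref{gibbs}, with $z$ replaced by $z(1-w(x,\cdot))$, and its density is $\rho^{(2)}(x,\cdot)/\rho(x)$. The fixed point equation gives $\nabla\gamma(x)=\E_x\sum_{y\in\xi}\nabla_xu(x,y)$. By \eqref{gnz},
$$
\sum_mP_mT[\psi_m]=\int\rho(x)\,\E_x\Big|\frac{\nabla\phi}\phi+\frac12\nabla\gamma-\frac12\sum_{y\in\xi}\nabla_xu(x,y)\Big|^2dx .
$$
Using also the convexity of $D$, we obtain
\begin{equation}\label{energy}
\sum_mP_m\,\cE_1[\psi_m]\le\int|\nabla\phi|^2+\frac14\int\rho(x)\Var_x\Big(\sum_{y\in\xi}\nabla_xu(x,y)\Big)dx+\cI,
\end{equation}
where $\cI$ is given by \eqref{ind} for the measure \eqref{gibbs}.

\subsubsection{Proof of Proposition \ref{upper}, Step 3}
It remains to choose $\phi$ and $w$. Let $\Phi>0$ be a minimizer in \eqref{A}; see \cite{LS2}. It solves $-\Delta\Phi+\mu_0\Phi=\frac54I_0\Phi^{3/2}$ with $\mu_0>0$ and decays exponentially. Harnack's inequality and interior estimates give $|\partial^\beta\Phi|\le C_\beta\Phi$ for all $\beta$. Fix a radial $\zeta\in C_c^\infty(\R^3)$ with $0\le\zeta\le1$ and $\zeta=1$ on the unit ball. Put
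$$
L=n^{-1/5},\qquad\phi=c_nn^{4/5}\Phi(x/L)\zeta(x/n),\qquad\bar\phi=n^{4/5}\Phi(x/L)+(1+|x|/L)^{-4},
$$
where $c_n$ ensures $\int\phi^2=n$. The cutoff has an exponentially small effect. Hence $\phi\le C\bar\phi\le C(\phi+1)$ and
\begin{equation}\label{phi}
\int|\nabla\phi|^2-I_0\int\phi^{5/2}\le-An^{7/5}+C,\qquad\int\bar\phi^{\,l}\le C_l\,n^{(4l-3)/5}\quad(l\ge1).
\end{equation}
With $\rho=\phi^2$ and $k_0=n^{4/15}$ we now define
\begin{gather*}
\jp=\sqrt{p^2+k_0^2},\qquad\omega=\sqrt{\jp^4+8\pi\rho(x)},\qquad\kappa=\sqrt{k_0^2+\phi(x)},\\
a=\zeta(p/n)\Big(\frac{8\pi}{\jp^2(\omega+\jp^2)}\Big)^{1/2},\qquad s=\frac1{1+\rho a^2}.
\end{gather*}
For $|p|\le n$ one has $s=\jp^2/\omega$, and for all $p$ these two quantities are comparable. Let $w=(a^{\rm W})^2$, where $a^{\rm W}$ is the Weyl quantization of $a$. Since $a$ is real, even in $p$ and compactly supported in $p$, the kernel of $w$ is smooth, real, symmetric and positive semidefinite.

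\medskip
\emph{Symbol calculus.} We write $b\in S(m)$ if $|\partial_x^\beta\partial_p^{\beta'}b|\le C_{\beta\beta'}\,m\,L^{-|\beta|}\jp^{-|\beta'|}$ uniformly in $n$. We use the same notation for the operator $b^{\rm W}$. Let $\fh=(L\jp)^{-1}\le1$. For admissible weights $m_j$, the composition theorem \cite[Thm.~18.5.4]{Ho} says the following. If $b_j\in S(m_j)$, then the symbol of $b_1^{\rm W}b_2^{\rm W}$ lies in $S(m_1m_2)$ and equals $b_1b_2+\frac1{2i}\{b_1,b_2\}$ modulo $S(\fh^2m_1m_2)$. The bounds depend only on those for the $b_j$ and on the constants in the conditions of slow variation and temperance. These constants are uniform in $n$ for the weights $\jp$ and $\bar\phi$. Indeed, $|\nabla\log\bar\phi|\le C/L$ and, since $k_0L=n^{1/15}$,
$$
\jp/\langle p'\rangle\le1+L|p-p'|,\qquad\bar\phi(x)/\bar\phi(y)\le C(1+k_0|x-y|)^{12}.
$$
The same then holds for sums, products and powers of these weights, and thus for $\omega\asymp\jp^2+\bar\phi$ and $\kappa^2\asymp k_0^2+\bar\phi$. In a symmetric product $b_1^{\rm W}b_2^{\rm W}b_1^{\rm W}$ the Poisson brackets cancel, so its symbol is $b_1^2b_2$ modulo $S(\fh^2m_1^2m_2)$.

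We have $\phi\in S(\bar\phi)$, $a\in S(\jp^{-1}\omega^{-1/2})$, $s\in S(\jp^2/\omega)$ and $\kappa^{-1}\in S(\kappa^{-1})$. The diagonal of a kernel is $(2\pi)^{-3}$ times the $p$ integral of its symbol. Hence
\begin{equation}\label{diag}
w(x,x)\le C\int\frac{dp}{\jp^2\omega}\le\frac C{\kappa(x)},
\end{equation}
which is at most $1/2$ for large $n$.

Let $\mathcal U=\phi w\phi$, $\Sigma=s^{\rm W}$ and $R=(1+\mathcal U)\Sigma-1$. The symbol of $\mathcal U$ is $\rho a^2$ modulo $S(\fh^2\omega/\jp^2)$, and $\{\rho a^2,s\}=0$. Therefore $R\in S(\fh^2)$. Given $f$, we use \eqref{BL} with $g=\phi\Sigma\phi f$. Then $\phi(f-wg)=(\Sigma-R)\phi f$, and
\begin{equation}\label{trial}
\int\rho|f-wg|^2+(g,wg)=(\phi f,\tilde\Sigma\phi f),\qquad\tilde\Sigma=\Sigma-\tfrac12(\Sigma R+R^*\Sigma)+R^*R .
\end{equation}
All these operators are real, so complex $f$ are allowed too. We have
$$
\tilde\Sigma-s^{\rm W}\in S(\mathfrak r),\qquad\mathfrak r=\frac{\fh^2\jp^2}\omega+\fh^4=\frac1{L^2\omega}+\frac1{L^4\jp^4}.
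$$
By \eqref{phi} and the choice of $k_0$,
\begin{equation}\label{rem}
\iint\frac{\bar\phi^2\,\mathfrak r}{p^2}\,dx\,dp\le C\int\bar\phi^2\Big(\frac1{L^2\kappa}+\frac1{L^4k_0^3}\Big)\le Cn^{2/5}\int\bar\phi^{3/2}+Cn\le Cn .
\end{equation}

\medskip
\emph{The Coulomb energy.} Take $f=e^{ip\cdot x}$ in \eqref{trial}. The right side is then the $x$ integral of the symbol of $\phi\tilde\Sigma\phi$, and this symbol is $\rho s+O(\bar\phi^2\mathfrak r)$. By \eqref{ind}, \eqref{BL} and \eqref{rem},
\begin{equation}\label{coul}
\cI\le\iint\frac{2\pi\rho}{p^2}(s-1)\frac{dx\,dp}{(2\pi)^3}+Cn .
\end{equation}

\medskip
\emph{The kinetic energy.} Fix $x$ and a coordinate $j$. Write $\partial_{x_j}u(x,\cdot)=f+f'$, where $f=\partial_{x_j}w(x,\cdot)$ and $f'=fw/(1-w)$. By \eqref{diag}, $|f'(y)|^2\le C|f(y)|^2/(\kappa(x)\kappa(y))$. The variance of the sum is at most $1+\kappa(x)^{-1}$ times that for $f$ plus $2\kappa(x)$ times that for $f'$. We apply \eqref{BL} to $\Var_x$, with $g=\phi\Sigma\phi f$ for $f$ and with $g=0$ for $f'$. By \eqref{pair} and \eqref{diag}, the density of $\E_x$ is at most $\rho(y)(1+C/\kappa(x)+C/\kappa(y))$. It follows that
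$$
\Var_x\Big(\sum_{y\in\xi}\partial_{x_j}u(x,y)\Big)\le\big(\phi f,(\tilde\Sigma+\kappa(x)^{-1}\mathcal B_1+\mathcal B_2)\phi f\big),
$$
where $\mathcal B_1\in S(1)$ and $\mathcal B_2\in S(\kappa^{-1})$ do not depend on $x$. For any operator $\mathcal B$, the number $(\phi f,\mathcal B\phi f)$ is the diagonal at $x$ of the kernel of $(-i\partial_j)w\phi\mathcal B\phi w(-i\partial_j)$. The terms with $\mathcal B_1$ and $\mathcal B_2$ are therefore bounded by
$$
\frac C\kappa\int\frac{\bar\phi^2}{\jp^2\omega^2}\,dp\le C .
$$
For $\mathcal B=\tilde\Sigma$ the product is symmetric, and its symbol is $p_j^2\rho a^4s+O(\mathfrak r/p^2)$. Since $\rho a^2=(1-s)/s$, \eqref{rem} shows that the second term on the right side of \eqref{energy} is at most
\begin{equation}\label{kin}
\iint\frac{p^2(1-s)^2}{4s}\frac{dx\,dp}{(2\pi)^3}+Cn .
\end{equation}

\medskip
\emph{The main term.} Let $\mathcal G(s)$ be the sum of the integrands in \eqref{coul} and \eqref{kin}. With $\omega_0=\sqrt{p^4+8\pi\rho}$ and $s_0=p^2/\omega_0$,
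$$
\mathcal G(s)=\frac12\Big(\omega_0-p^2-\frac{4\pi\rho}{p^2}\Big)+\frac{\omega_0}4\Big(\frac s{s_0}+\frac{s_0}s-2\Big).
$$
By \eqref{foldy} the first term integrates to $-I_0\int\phi^{5/2}$. For $|p|\le n$ we have $(s/s_0)^2=1+y$ with $0\le y\le16\pi\rho k_0^2\jp^2/(p^4\omega^2)$. So the second term is at most
$$
\omega\min\{\sqrt y,y^2\}\le C\phi\min\{k_0^2/p^2,\ k_0^4/p^4\},
$$
whose integral is at most $Ck_0^3\int\phi\le Cn$. For $|p|>n$ we have $s_0\le s\le1$. The second term is then at most its value at $s=1$, which is bounded by $C\rho^2/|p|^6$. This contributes at most $Cn^{-3}\int\rho^2\le C$.

Inserting these bounds into \eqref{energy} and using \eqref{phi} proves Proposition \ref{upper}, and with it Theorem \ref{main}. \qed

\appendix

\section{Proof of Theorem \ref{main2}}

The upper bound follows from $\inf\spec H_\alpha^{(N)}\le\alpha^2E_1(N)$ and Theorem \ref{main}. For the lower bound we freeze the phonon field during short time intervals, and we control the error by the two-component Bose gas. H\"older's inequality in path space was used in a similar way for the bipolaron in \cite{FLST}. Constants may now depend on $\alpha$.

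Let $X_t$ be Brownian motion in $\R^{3N}$ with generator $\Delta$, and let $\beta\ge2$. Put $\mu_t=\sum_j\delta_{X_{t,j}}$ for $0\le t\le\beta$ and $\mu_t=0$ otherwise. With $V(x)=\sum_{i<j}|x_i-x_j|^{-1}$, define
$$
\cC(t)=\int_\R D(\mu_s,\mu_{s+t})\,ds,\qquad\overline\cC=\int_0^\infty e^{-t}\cC(t)\,dt,\qquad\cV=\int_0^\beta V(X_t)\,dt .
$$
By Feynman's formula \cite{Fe,DV}, the expectation of $e^{-\beta H_\alpha^{(N)}}$ in the product of a function $f$ and the phonon vacuum is $\int f(x)\,\E_x[f(X_\beta)e^{\alpha(\overline\cC-\cV)}]\,dx$. The semigroup preserves positivity in the Schr\"odinger representation. So these vectors, with $0\le f\in C_c$, determine the bottom of the spectrum, and
\begin{equation}\label{fk}
-\inf\spec H_\alpha^{(N)}\le\limsup_{\beta\to\infty}\beta^{-1}\Gamma(\overline\cC-\cV),\qquad\Gamma(F)=\log\sup_x\E_xe^{\alpha F}.
\end{equation}
By H\"older's inequality $\Gamma$ is convex.

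\begin{lemma}\label{heat}
Let $Y$ be a locally integrable potential on $\R^d$, where $d=3N$ or $6N$. Assume that $Y$ is bounded below by $-CN^2$ times an average of terms of the form $|x_i-y|^{-1}$ or $|x_i-x_j|^{-1}$, and that $-\Delta+Y\ge-\mathcal N$ with $\mathcal N\ge0$. Then for $0\le t\le1$,
$$
\sup_x\E_x\exp\Big(-\int_0^tY(X_s)\,ds\Big)\le e^{t\mathcal N+CN\log N}.
$$
\end{lemma}

\begin{proof}
Jensen's inequality and Khasminskii's lemma \cite{Si} give $\E_xe^{-2\int_0^tY}\le2e^{CN^4t}$. This settles the case $t\le t_0=N^{-4}$. By the Schwarz inequality it also shows that $e^{-t_0(-\Delta+Y)}$ maps $L^2$ to $L^\infty$ with norm at most $Ct_0^{-d/4}$. For $t>t_0$, the paths with $|X_t-x|\le N^3$ therefore contribute at most $Ct_0^{-d/4}e^{t\mathcal N}(2N^3)^{d/2}$. The other paths have probability at most $C^Ne^{-N^6/8}$, so they contribute $O(1)$ by the Schwarz inequality.
\end{proof}

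\emph{Freezing the field.} The measure $\sigma_t=\int_{-\infty}^te^{s-t}\mu_s\,ds$ depends only on the past and has mass at most $N$. One checks that $\int_\R D(\sigma_t)\,dt=\overline\cC$. Let $0<\delta\le1$. For $0\le\vartheta<\delta$ let $[t]$ be the largest point of $\vartheta+\delta\mathbb Z$ not exceeding $t$, and put
$$
\mathcal P_\vartheta=\int_0^\beta\big(2D(\sigma_{[t]},\mu_t)-D(\sigma_{[t]})-V(X_t)\big)dt .
$$
On each time step, conditionally on the past, $-\alpha$ times the integrand is a fixed potential $Y$. By linearization and scaling, $-\Delta+Y\ge\alpha^2E_1(N)$. The Markov property and Lemma \ref{heat} give
\begin{equation}\label{frozen}
\Gamma(\mathcal P_\vartheta)\le\beta\big(\alpha^2|E_1(N)|+C\delta^{-1}N\log N\big).
\end{equation}
Let $\mathcal P$ be the average of $\mathcal P_\vartheta$ over $\vartheta$. Under this average $t-[t]$ is uniform in $[0,\delta)$, so
$$
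\mathcal P\ge\frac2\delta\int_0^\delta\!\int_0^\infty e^{-t}\cC(t+s)\,dt\,ds-\overline\cC-\cV=\overline\cC-\cV-\int_0^\delta b(t)\big(\cC(t)-\overline\cC\big)dt,
$$
where $b(t)=2(e^{\delta-t}-1)/\delta\in[0,4]$. With $b_0=\int_0^\delta b$ this becomes
\begin{equation}\label{convex}
\overline\cC-\cV\le\frac1{1+b_0}\Big(\mathcal P+\int_0^\delta b(t)\big(\cC(t)-\cV\big)dt\Big).
\end{equation}
The right side is a convex combination.

\medskip
\emph{Short times.} Let $W(x,y)=V(x)+V(y)-\sum_{i,j}|x_i-y_j|^{-1}$ be the potential of the two-component gas. Conlon, Lieb and Yau \cite{CLY} proved that $-\Delta+3\alpha W\ge-CN^{7/5}$ on $\R^{6N}$. For $0<t\le\delta$ we have
$$
\cC(t)-\cV\le-\frac12\int_0^{\beta-t}W(X_s,X_{s+t})\,ds .
$$
Divide $[0,\beta-t]$ into at most $2\beta/t$ consecutive intervals of length $t/2$, the last one possibly shorter. Each involves the path during a time of at most $3t/2$. Sort the intervals by their index modulo $3$, and let $g=\sqrt{\delta/t}\ge1$. H\"older's inequality and the Markov property give
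$$
\Gamma(\cC(t)-\cV)\le\frac{2\beta}{3gt}\log\sup_{x,\,t'\le t/2}\E_x\exp\Big(-\frac{3g\alpha}2\int_0^{t'}W(X_s,X_{s+t})\,ds\Big).
$$
Let $\mathsf p$ be the heat kernel at time $t/2$, and let $(X,X')$ be Brownian motion in $\R^{6N}$. The last expectation equals
$$
\int dy\;\E_{(x,y)}\Big[\mathsf p(X_{t/2},y)\exp\Big(-\frac{3g\alpha}2\int_0^{t'}W(X_s,X'_s)\,ds\Big)\Big].
$$
A Gaussian integration gives $\int(\E_x\mathsf p(X_{t/2},y)^2)^{1/2}dy=C^N$. By the Schwarz inequality it remains to bound $\sup\E\exp(-3g\alpha\int_0^{t'}W)$. Brownian scaling replaces $g$ by $1$ and $t'$ by $g^2t'\le\delta$. Lemma \ref{heat} now yields
\begin{equation}\label{short}
\Gamma(\cC(t)-\cV)\le\frac{C\beta}{\sqrt{\delta t}}\big(\delta N^{7/5}+N\log N\big).
\end{equation}

Combining \eqref{fk}--\eqref{short} with the convexity of $\Gamma$, we arrive at
$$
\inf\spec H_\alpha^{(N)}\ge\alpha^2E_1(N)-C\big(\delta N^{7/5}+\delta^{-1}N\log N\big).
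$$
The choice $\delta=N^{-1/5}\sqrt{\log N}$ and Theorem \ref{main} complete the proof. \qed

\end{document}
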